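\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The quadratic barrier for the largest prime factor of the Mersenne numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $P(k)$ for the largest prime factor of $k$. From a recently
announced zero-free strip for Hecke $L$-functions we deduce that
$P(2^n-1)\gg\varphi(n)^2/\log\log n$ for all $n\le x$ with
$O(x/(\log x)^A)$ exceptions, for any fixed $A$. Adding the $abc$
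conjecture, we obtain
$$
P(2^n-1)\gg \varphi(n)^2\,\frac{\log n}{\log\log n}
$$
for almost all $n$, and for almost all prime $n$. This exceeds the
lower bound $\varphi(n)^2$ conjectured by C.~L.~Stewart in 1977. The
main tool for the first estimate is the unconditional bound
$v_p(2^{p-1}-1)\ll\log p$.
\end{abstract}

\section{Main Results}

Let $P(k)$ denote the largest prime factor of an integer $k>1$. We fix
coprime integers $a>b\ge1$ and write $\Phi_n=\Phi_n(a,b)$ for the
$n$-th cyclotomic factor of $a^n-b^n$. The Mersenne numbers are the
case $(a,b)=(2,1)$.

Ford, Luca and Shparlinski~\cite{FLS} showed that
$\sum_n(\log n)^\gamma/P(2^n-1)$ converges when $\gamma<1/2$.
Stewart~\cite{S13} later proved that
$$
P(a^n-b^n)>n\exp\left(\frac{\log n}{104\log\log n}\right)
$$
for large $n$, and Jaswal~\cite{Jas} has recently obtained
$P(a^n-b^n)\ge n^{3/2-\varepsilon}$ for almost all $n$. Under the
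Generalized Riemann Hypothesis, Murata and Pomerance~\cite{MP} had
reached $n^{4/3}/\log\log n$ for $2^n-1$ and almost all $n$. Under
the $abc$ conjecture, Murty and Wong~\cite{MW} reached
$n^{2-\varepsilon}$ for all large $n$. Stewart~\cite[p.~430]{S77}
conjectured that
\begin{equation}
\label{eq:conj} P(\Phi_n)\gg\varphi(n)^2 .
\end{equation}

Our aim is to approach the size~\eqref{eq:conj}, and then to pass it.
We use the following two statements.

\begin{description}
\item[(Z)] If $F$ is a cyclotomic field containing the twelfth roots
of unity, then no $L$-function of a finite-order Hecke character of
$F$ vanishes in the half-plane $\Re s>1-10^{-6}$.
\item[(ABC)] For every $\varepsilon>0$, all coprime positive integers
$u,v$ satisfy $u+v\ll_\varepsilon\rad(uv(u+v))^{1+\varepsilon}$.
\end{description}

Statement (Z) is Theorem~1.2 of the preprint~\cite{OAI}. A proof of
(ABC) has also been announced; see~\cite[Section~5]{H10}, where it is
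attributed to OpenAI and applied. We have not verified either proof,
so we list these statements as hypotheses wherever they are used.

\begin{thm}
\label{thm:main} Assume {\rm (Z)}, and let $A>0$. There are a constant
$c=c(a,b,A)>0$ and a set $\cE$ of positive integers, with
$O(x/(\log x)^A)$ elements up to $x$, such that the following hold.
\begin{itemize}
\item[\rm(i)] For all $n\notin\cE$,
$$
P(\Phi_n)\ge c\,\frac{\varphi(n)^2}{\log\log n}.
$$
\item[\rm(ii)] Assume also {\rm (ABC)}, and let $\varepsilon>0$. For
all sufficiently large $n\notin\cE$ with $\varphi(n)\ge\varepsilon n$,
$$
P(\Phi_n)\ge c\,\varphi(n)^2\,\frac{\log n}{\log\log n}.
$$
\end{itemize}
\end{thm}

The integers with $\varphi(n)<\varepsilon n$ have upper density
$O(\varepsilon)$. Hence, under both hypotheses, the inequality in~(ii)
holds for almost all $n$, and $P(2^n-1)/n^2\to\infty$ on a set of
asymptotic density one. For $A>1$ the set $\cE$ is also negligible
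among the primes, so
$$
P(2^q-1)\gg q^2\,\frac{\log q}{\log\log q}
$$
for almost all primes $q$. For series of the kind considered
in~\cite{FLS} we get the following.

\begin{cor}
\label{cor:series} Under {\rm (Z)}, the first of the series
$$
\sum_{n\ge2}\frac{n(\log n)^\gamma}{P(a^n-b^n)},\qquad
\sum_{q\ \mathrm{prime}}\frac{q(\log q)^\gamma}{P(a^q-b^q)}
$$
converges for $\gamma<-1$. Under {\rm (Z)} and {\rm (ABC)}, the
second converges for $\gamma<1$.
\end{cor}

For comparison, conjecture~\eqref{eq:conj} gives the ranges
$\gamma<-1$ and $\gamma<0$, respectively.

Most of the paper is spent on the next estimate, which takes the place
of (ABC) in Theorem~\ref{thm:main}(i). It needs no hypothesis.

\begin{thm}
\label{thm:depth} There is an absolute constant $C$ such that
$$
v_p(a^{p-1}-b^{p-1})\le C\log a\,\log p
$$
for every prime $p\nmid ab$.
\end{thm}

Section~\ref{sec:notation} fixes the notation.
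Section~\ref{sec:motiv} explains why earlier arguments stop at or
before $n^2$, and which of their ideas we use.
Section~\ref{sec:tools} collects standard results.
Theorem~\ref{thm:depth} is proved in Section~\ref{sec:depth}, and
Theorem~\ref{thm:main} and its corollary in Section~\ref{sec:proof}.

\section{Notation}
\label{sec:notation}

The letters $p,q$ denote primes, $v_p$ is the $p$-adic valuation,
$\varphi$ is the Euler function, and $\rad(k)$ is the product of the
primes dividing $k$. We put $x_+=\max\{x,0\}$ and
$\cA(x)=\cA\cap[1,x]$, and $\|f\|$ is the maximum norm of a vector
$f$. Outside Section~\ref{sec:depth}, implied constants may depend on
$a$, $b$ and $A$.

Let $\alpha=a/b$. For $p\nmid ab$, the \emph{depth} of $p$ is
$h_p=v_p(a^{p-1}-b^{p-1})$. We let $\cP_n$ be the set of primes
$p\nmid ab$ modulo which $\alpha$ has order $n$. These sets are
pairwise disjoint. The \emph{index} of $p\in\cP_n$ is the integer
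$(p-1)/n$.

\section{Motivation}
\label{sec:motiv}

Apart from a factor at most $n$, the number $\Phi_n$ is the product of
$p^{h_p}$ over $p\in\cP_n$, and $\log\Phi_n\asymp\varphi(n)$. The sum
of $\log p$ over the primes $p\equiv1\pmod n$ up to a fixed power
$y\ge n^{3/2}$ of $n$ is $O(y/\varphi(n))$. Comparing the two leads
to~\eqref{eq:conj} if the depths are bounded. There are therefore two
separate obstacles.

\begin{description}
\item[A.] \emph{The depths may be large.} The bound of~\cite{S13} for
a single prime has the shape $h_p\le p^{1-o(1)}$. Jaswal's bound is
$h_p\ll p^{1/2}$ on average, and it leads to his exponent $3/2$.

\item[B.] \emph{Most primes $p\equiv1\pmod n$ up to about $n^2$ might
lie in $\cP_n$.} No information on depths excludes this, not even
(ABC); compare~\cite[Remark~3.2]{Jas}. For prime $n$ and $p$ slightly
larger than $n^2$, the order $n$ is just below $\sqrt p$. The
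Chebotarev theorem gives nothing for an individual index of this size,
even under the Generalized Riemann Hypothesis. Results on the divisors
of $p-1$, as in Erd\H os and Murty~\cite{EM} and Ford~\cite{Ford},
save only a small power of $\log p$.
\end{description}

For {\bf B} we follow Hooley~\cite{Hoo} and Murata and
Pomerance~\cite{MP} in counting primes that split in Kummer fields.
We apply this only to small divisors of the index. It shows that, for
most $n$, the index is usually a number of size $(\log n)^{O(1)}$
times a number without small prime factors. A sieve then saves a
factor $\log n/\log\log n$. The argument says nothing about prime
indices close to $n$, and for this reason we do not obtain any
exponent larger than $2$.

For {\bf A} we start from an idea in Zhang's work on the $abc$
conjecture~\cite{Zh}, which we know through Pasten's
paper~\cite{Pas}. One finds many powers of $\alpha$ whose residues,
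after a common scaling, are somewhat smaller than the modulus. Each of
them gets its own variables in an interpolation determinant with
weighted degrees. The height inequality~\cite[Lemma~3.1]{Pas} has an
error term exponential in the number of variables. We need about
$p\log p$ variables and a logarithmic error. To get this we use a
chain of $O(\log p)$ points with linearly decreasing weights, and we
divide the determinant by explicit binomials that account for nearly
all of its degree. Non-vanishing comes from semistability, a technique
going back to Faltings and W\"ustholz~\cite{FW}.

\section{Main Tools}
\label{sec:tools}

The first lemma is classical; see~\cite[Lemmas~2.1 and~2.2]{Jas} for
this form.

\begin{lem}
\label{lem:mass} For all large $n$, every $p\in\cP_n$ divides $\Phi_n$
and satisfies $v_p(a^n-b^n)=h_p$, and
$$
\sum_{p\in\cP_n}h_p\log p\ge\tfrac12\varphi(n)\log a.
$$
\end{lem}

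The slope of a vector bundle on a curve is its degree divided by its
rank. A bundle is semistable if no nonzero subsheaf has larger slope.
A bundle that is not semistable has a unique maximal destabilizing
subsheaf, and this subsheaf is saturated. For these facts and the next
lemma, see~\cite[Section~6.4]{Laz}.

\begin{lem}
\label{lem:sym} On a smooth complex projective curve, the symmetric
powers of a semistable bundle are semistable. A semistable bundle of
negative slope has no nonzero section.
\end{lem}

The Mahler measure $\mathsf M(\Psi)$ of a polynomial is the geometric
mean of $|\Psi|$ on the unit torus. It is multiplicative. We also need
Mahler's inequality~\cite{Mah}.

\begin{lem}
\label{lem:mahler} If $\Psi$ has degree $d_s$ in the variable $u_s$,
then the coefficient of $\prod_su_s^{i_s}$ in $\Psi$ has absolute
value at most $\mathsf M(\Psi)\prod_s\binom{d_s}{i_s}$.
\end{lem}

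Hypothesis (Z) enters only through the following lemma;
compare~\cite[Section~2]{OAI} for prime $d$. Put $\delta=10^{-6}$.

\begin{lem}
\label{lem:split} Assume {\rm (Z)}. For $d\ge1$ and $y\ge2$, the
number of primes $p\le y$, $p\nmid ab$, whose index is divisible by
$d$ is
$$
\ll\frac{y}{d\varphi(d)}+y^{1-\delta/2}\log(2d).
$$
\end{lem}

\begin{proof}
These primes split completely in $L=\Q(\zeta_d,\alpha^{1/d})$. Its
degree satisfies $n_L\gg d\varphi(d)$ by~\cite[Proposition~4.1]{Wag}.
Its discriminant satisfies $\log|d_L|\ll n_L\log(2d)$
by~\cite[Proposition~6]{Ser}.

The field $L'=L(\zeta_{12d})$ is abelian over $\Q(\zeta_{12d})$, so by
(Z) its zeta function has no zero with $\Re s>1-\delta$. It is also
abelian over $L$, so $\zeta_{L'}/\zeta_L$ is entire. Thus $\zeta_L$ has
no such zero either. By~\cite[Lemmas~5.4 and~5.6]{LO}, on the line
$\Re s=1-\delta/2$ we therefore have
$$
\zeta_L'(s)/\zeta_L(s)\ll\log|d_L|+n_L\log(|s|+2).
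$$
Moving the integral of $-\Gamma(s)y^s\zeta_L'(s)/\zeta_L(s)$ from
$\Re s=2$ to this line gives
$$
\sum_{\mathfrak p}\sum_{j\ge1}(\log N\mathfrak p)\,
e^{-N\mathfrak p^j/y}=y+O\left(n_Ly^{1-\delta/2}\log(2d)\right).
$$
Each completely split $p\le y$ contributes $\gg n_L$ to the left side.
\end{proof}

\section{Proof of Theorem~\ref{thm:depth}}
\label{sec:depth}

Since $h_p\log p\le(p-1)\log a$, we may assume that $p$ exceeds a
large absolute constant. In this section we put
$$
n=p-1,\qquad h=h_p,\qquad k=\lfloor e^{-12}p\rfloor,
$$
$$
R=\lceil40\log p\rceil,\qquad S=2R,\qquad N=kR.
$$
The indices $s,s'$ always run over $0,\ldots,S-1$. Define
$$
\sigma_s=\frac{S-s}{h},\qquad W=\sum_s\sigma_s=\frac{R(S+1)}{h},\qquad
\kappa=\frac{nW}{N}=\frac{n(S+1)}{kh}.
$$
If $\kappa>1/(2\log a)$, the theorem holds for $p$. So we suppose that
\begin{equation}
\label{eq:kappa} \kappa\le\frac1{2\log a}
\end{equation}
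and derive a contradiction. In particular $\sigma_s\le W/R\le\kappa<1$.

\subsection{The matrix}

There are exactly $nk$ pairs $(c,j)$ with $1\le c\le n$ and $0\le j<n$
for which $c\alpha^j$ is congruent modulo $p$ to one of $1,\ldots,k$.
Hence, for some $c$, there are distinct $j_1,\ldots,j_k\in[0,n)$ and
integers $\rho_i$ with
\begin{equation}
\label{eq:rho} \rho_i\equiv c\alpha^{j_i}\pmod p,\qquad
1\le\rho_i\le e^{-12}p .
\end{equation}

We identify the ring $(\Z[t]/(t^R))^k$ with $\Z^N$, using the basis
$1,t,\ldots,t^{R-1}$ in each of the $k$ factors. We call these factors
\emph{blocks}. Let $D(u)$ be the diagonal matrix acting as $u^{j_i}$
on the $i$-th block. Let $\mathbf j\in\Z^N$ be its vector of
exponents.

Let $f_s\in\Z^N$ be the vector $((\rho_i+pt)^s)_{1\le i\le k}$ divided
by the greatest common divisor of its coordinates. This divisor is
prime to $p$. Before the division, the coordinates in the $i$-th block
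are $\binom sl\rho_i^s(p/\rho_i)^l$ for $0\le l<R$. Therefore
\begin{equation}
\label{eq:fsize} \log\|f_s\|\le s\log(2p)-12(s-R+1)_+ .
\end{equation}
Also, since $\binom sl$ is a polynomial in $s$ of degree $l$,
\begin{equation}
\label{eq:indep} \text{in each block, any $R$ of the $f_s$ have
independent projections.}
\end{equation}

Let $K$ tend to infinity through integers for which $w=WK/N$ is an
integer. For the rest of this section, $O$ and $o$ refer to this
limit, with all the preceding data fixed. Let $\cM$ be the set of
vectors $\mu=(\mu_0,\ldots,\mu_{N-1})$ of non-negative integers with
sum $K$, and put
$$
M=\#\cM,\qquad \Omega=\frac{MK^2}{N(N+1)}.
$$
The mean of $\mu_l$ over $\cM$ is $K/N$. The means of $\mu_l\mu_{l'}$
for $l\ne l'$ and of $\binom{\mu_l}2$ both equal $K(K-1)/(N(N+1))$.
Thus
\begin{equation}
\label{eq:mom} \sum_{\mu}\mu_l\mu_{l'}=(1+o(1))\Omega\quad(l\ne l'),
\qquad \sum_\mu\mu_l^2=(2+o(1))\Omega .
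\end{equation}
Note that $KM\log K=o(\Omega)$.

The \emph{columns} of our matrix are the monomials $z^xY^y$, where
$Y=(Y_0,\ldots,Y_{N-1})$, $y\in\cM$, $x\in\Z$, and
$$
0\le m<nw,\qquad m=m(x,y)=nx-\mathbf j\cdot y .
$$
For each $i=0,\ldots,w-1$, exactly $M$ columns have
$m\in[in,(i+1)n)$. So there are $wM$ columns, and all have
$0\le x\le2K$.

The \emph{rows} are the triples $(s,r,\mu)$ with $\mu\in\cM$ and $r$
an integer, $0\le r<\sigma_s\mu_0$. There are $\sigma_sMK/N+O(M)$ rows
with a given $s$, and $wM+O(M)$ in all. By~\eqref{eq:mom}, summing over
the rows with a given $s$,
\begin{equation}
\label{eq:rows} \sum\mu_0=(2\sigma_s+o(1))\Omega,\qquad
\sum\mu_1=(\sigma_s+o(1))\Omega .
\end{equation}

A \emph{frame at $s$} is an invertible $N\times N$ matrix with first
column $f_s$. Fix frames $B_s\in\mathrm{GL}_N(\Z)$, independent of
$K$, and indeterminates $u_s$. The entry in row $(s,r,\mu)$ of a column
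is the coefficient of $\tau^rX^\mu$ in that monomial after the
substitution
\begin{equation}
\label{eq:subst} z=u_s^n(1+\tau),\qquad Y=D(u_s)^{-1}B_sX .
\end{equation}
Explicitly, with $[X^\mu]$ denoting a coefficient, the entry is
\begin{equation}
\label{eq:entry} \binom xr\,u_s^{m}\,[X^\mu](B_sX)^y .
\end{equation}

We shall change frames several times. Another frame at $s$ has the
form $B_sQ$, where $Q$ fixes the first basis vector. The variable
$X_0$ occurs only in the first coordinate of $QX$, so
$[X^\mu](QX)^{\mu'}=0$ unless $\mu_0'\ge\mu_0$. The new row
$(s,r,\mu)$ is thus the combination of the old rows $(s,r,\mu')$ with
coefficients $[X^\mu](QX)^{\mu'}$, and all the rows needed belong to
the matrix. This row operation is block triangular. Its diagonal blocks
are symmetric powers of the lower right $(N-1)\times(N-1)$ corner of
$Q$. Its determinant is therefore
\begin{equation}
\label{eq:frame} (\det Q)^{\sum\mu_1},
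\end{equation}
with the sum as in~\eqref{eq:rows}.

\subsection{Non-vanishing}

\begin{lem}
\label{lem:rank} When $u_s=\alpha^s$ for all $s$, the columns are
linearly independent.
\end{lem}

\begin{proof}
Suppose that a nonzero combination $F(z,Y)$ of the columns is killed
by all rows. Put $G(u,T)=F(u^n,D(u)^{-1}T)$. The monomial $z^xY^y$
becomes $u^mT^y$. So $G$ is a nonzero form of degree $K$ in $T$, whose
coefficients are polynomials in $u$ of degree at most
$nw-1=\kappa K-1$. By~\eqref{eq:subst}, the coefficient of $X^\mu$ in
\begin{equation}
\label{eq:G} G\bigl(u,D(u/\alpha^s)B_sX\bigr)
=F\bigl(u^n,D(\alpha^s)^{-1}B_sX\bigr)
\end{equation}
vanishes to order at least $\sigma_s\mu_0$ at each point
$u=\xi\alpha^s$ with $\xi^n=1$.

Let $\Gamma$ be the smooth projective model of the curve
$$
\varpi^h=\prod_s(u^n-\alpha^{ns}).
$$
The right side has simple roots. So the map $\pi:\Gamma\to\PP^1$ given
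by $u$ has degree $h$, there is a single point $(s,\xi)$ above
$\xi\alpha^s$, and $\varpi$ is a local parameter there.

Let $V$ be the space of complex linear forms in $T$. Let
$\cV\subset V\otimes\cO_\Gamma$ be the sheaf of those $\ell$ for which
$\ell(D(u/\alpha^s)f_s)$ vanishes to order at least $h\sigma_s=S-s$ at
every $(s,\xi)$. It has rank $N$ and degree $-nhW$, so its slope is
$-h\kappa$. Near $(s,\xi)$, define linear forms $X_l$ by
$T=D(u/\alpha^s)B_sX$. Then
$\varpi^{S-s}X_0,X_1,\ldots,X_{N-1}$ is a local basis of $\cV$. The
vanishing of the coefficients of~\eqref{eq:G} now says that $G$ is a
section of
$$
\Sym^K\cV\otimes\pi^*\cO_{\PP^1}(\kappa K-1).
$$
This bundle has slope $-h$. By Lemma~\ref{lem:sym}, it suffices to
show that $\cV$ is semistable.

Suppose that it is not, and let $\cF$ be its maximal destabilizing
subsheaf, of rank $\varrho$. The sheaf $\cV$ is preserved by the Galois
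group of $\pi$, and by the maps
$(u,\varpi,T)\mapsto(\xi u,\varpi,D(\xi)T)$ with $\xi^n=1$. By
uniqueness, so is $\cF$. By Galois descent, its generic fibre is
defined over $\C(u)$. Hence $\cF=\pi^*\cG\cap\cV$ for a subbundle
$\cG$ of $V\otimes\cO_{\PP^1}$ that is invariant under the $n$-th
roots of unity.

The bundle $\cG$ is a direct sum of line bundles of non-positive
degree. So, if $H\subset V$ is its space of global sections and
$\varrho_0=\dim H$, then
$$
\deg\cG\le-(\varrho-\varrho_0).
$$
The space $H$ is invariant under all $D(\xi)$, and the $j_i$ are
distinct modulo $n$. Therefore $H=\bigoplus_iH_i$, where $H_i$ consists
of forms on the $i$-th block. Choose $i$ with
$\varrho_1=\dim H_i\ge\varrho_0/k$.

Let $J$ be the set of $s$ such that $H_i$ does not annihilate $f_s$.
If $\varrho_1\ge1$, then by~\eqref{eq:indep} at most $R-\varrho_1$
indices lie outside $J$. As $\sigma_s\le W/R$, we get
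$$
\sum_{s\in J}\sigma_s\ge\frac{\varrho_1W}{R}\ge\frac{\varrho_0W}{N}.
$$
This is also true when $\varrho_1=0$. For $s\in J$, some element of
$H_i$ is nonzero on $D(\xi)f_s$ for every $\xi$. So $\cF$ has colength
$h\sigma_s$ in $\pi^*\cG$ at each of the $n$ points $(s,\xi)$. Since
$\kappa\le1$, it follows that
$$
\deg\cF\le-h(\varrho-\varrho_0)-nh\,\frac{\varrho_0W}{N}
\le-h\kappa\varrho .
$$
Thus $\cF$ does not destabilize $\cV$, a contradiction.
\end{proof}

By Lemma~\ref{lem:rank} we can fix a $wM\times wM$ minor
$\Delta\in\Z[u_0,\ldots,u_{S-1}]$ with
$$
\Delta(1,\alpha,\ldots,\alpha^{S-1})\ne0 .
$$
It omits only $O(M)$ rows.

\subsection{Divisibility}

The next lemma will be used both at the prime $p$ and along the
hypersurfaces $u_s^n=u_{s'}^n$.

\begin{lem}
\label{lem:local} Let $\cO$ be a discrete valuation ring with valuation
$v$, and give the $u_s$ values in $\cO^\times$. Let $I$ be a nonempty
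set of indices and $g>0$, with $v(u_s^n-u_{s'}^n)\ge g$ for
$s,s'\in I$. Let $e_0,\ldots,e_{N-1}$ be a basis of $\cO^N$, and let
$\lambda_0,\ldots,\lambda_{N-1}\ge0$ have sum $\Lambda$. Suppose that
for every $s\in I$ there is an index $l(s)$ such that
$$
D(u_s)^{-1}f_s=\sum_lc_{s,l}e_l,\qquad v(c_{s,l(s)})=0,\qquad
v(c_{s,l})\ge\lambda_{l(s)}-\lambda_l .
$$
If these data are independent of $K$, then
$$
\frac{v(\Delta)}{\Omega}\ge
\sum_{s\in I}\sigma_s\bigl(\Lambda+\lambda_{l(s)}-g\sigma_s\bigr)
-\frac1{2g}\Bigl(\Lambda^2+\sum_l\lambda_l^2\Bigr)+o(1).
$$
\end{lem}

\begin{proof}
For $s\in I$, pass to the frame with columns $f_s$ and $D(u_s)e_l$,
$l\ne l(s)$. It lies in $\mathrm{GL}_N(\cO)$. So $\Delta$ is an
$\cO$-linear combination of maximal minors of the new matrix, and it
is enough to bound these.

For $s\in I$, give $X_0$ the weight $\lambda_{l(s)}$, and give the
variable attached to $e_l$ the weight $\lambda_l$. Let $\omega_s(\mu)$
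be the resulting weight of $X^\mu$. Define the weight of the row
$(s,r,\mu)$ to be $\omega_s(\mu)-gr$ if $s\in I$, and $0$ otherwise.

Let $z_*=u_s^n$ for one fixed $s\in I$, and write $Y=\sum_lZ_le_l$.
Every column is an $\cO$-linear combination of monomials
$(z-z_*)^{r'}Z^{\mu'}$ with $r'\ge0$ and $\mu'\in\cM$. For $s\in I$,
the substitution~\eqref{eq:subst} turns $z-z_*$ into
$(u_s^n-z_*)+u_s^n\tau$. It turns $Z_l$ into $c_{s,l}X_0$, plus the
variable attached to $e_l$ if $l\ne l(s)$. Hence the row $(s,r,\mu)$
takes on this monomial a value of valuation at least
$$
g(r'-r)+\omega_s(\mu)-\lambda\cdot\mu' .
$$
The rows with $s\notin I$ take values in $\cO$. In either case the
valuation is at least the weight of the row minus
$(\lambda\cdot\mu'-gr')_+$.

We now apply the Cauchy--Binet formula. The $O(M)$ omitted rows have
weights $O(K)$, so every maximal minor has valuation at least
$$
\sum_{s\in I}\sum_{\mu}\sum_{0\le r<\sigma_s\mu_0}
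\bigl(\omega_s(\mu)-gr\bigr)
-\sum_{\mu'}\sum_{r'\ge0}(\lambda\cdot\mu'-gr')_+-O(KM).
$$
Up to $O(KM)$, this equals
$$
\sum_{s\in I}\sum_\mu\Bigl(\sigma_s\mu_0\,\omega_s(\mu)
-\frac{g\sigma_s^2\mu_0^2}2\Bigr)
-\frac1{2g}\sum_{\mu'}(\lambda\cdot\mu')^2 ,
$$
and~\eqref{eq:mom} gives the result.
\end{proof}

\begin{lem}
\label{lem:factor} There are non-negative integers $m_s$ and
$m_{ss'}=(\sigma_s\sigma_{s'}+o(1))\Omega$ such that
\begin{equation}
\label{eq:factor}
\Delta=\Psi\cdot\prod_su_s^{m_s}\prod_{s<s'}(u_s^n-u_{s'}^n)^{m_{ss'}},
\end{equation}
where $\Psi\in\Z[u_0,\ldots,u_{S-1}]$ has degree
$d_s\le(\kappa\sigma_s+o(1))\Omega$ in $u_s$.
\end{lem}

\begin{proof}
Fix $s<s'$ and $\xi$ with $\xi^n=1$. Let $\cO$ be the localization of
$\C[u_0,\ldots,u_{S-1}]$ at the prime $u_s-\xi u_{s'}$.
By~\eqref{eq:indep}, the vectors $e_0=D(u_s)^{-1}f_s$ and
$e_1=D(u_{s'})^{-1}f_{s'}$ are independent over the residue field, so
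they extend to a basis of $\cO^N$. Apply Lemma~\ref{lem:local} with
$I=\{s,s'\}$, $g=1$ and $\lambda=(\sigma_s,\sigma_{s'},0,\ldots,0)$.
It gives $v(\Delta)\ge(\sigma_s\sigma_{s'}+o(1))\Omega$. This holds for
all $s<s'$ and all $\xi$. By Gauss's lemma we
obtain~\eqref{eq:factor}, and we may choose the $m_s$ so that no $u_s$
divides $\Psi$.

Call the difference between the largest and the smallest exponent of
$u_s$ in a polynomial its \emph{width}. Widths add under
multiplication, and $\Psi$ has width $d_s$. The minor $\Delta$ contains
$L=\sigma_sMK/N+O(M)$ rows with index $s$. By~\eqref{eq:entry}, every
exponent of $u_s$ in $\Delta$ is a sum of the values of $m$ on $L$
distinct columns. When the columns are ordered by $m$, the $i$-th has
$m=ni/M+O(1)$. So the width of $\Delta$ is at most
$$
L\Bigl(nw-\frac{nL}M\Bigr)+O(L)
=n\sigma_s(W-\sigma_s)\Bigl(1+\frac1N\Bigr)\Omega+o(\Omega).
$$
The binomials in~\eqref{eq:factor} have total width
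$n\sigma_s(W-\sigma_s)\Omega+o(\Omega)$. Subtracting gives
$d_s\le nW\sigma_s\Omega/N+o(\Omega)$, as required.
\end{proof}

We can now define the nonzero integer
$$
\Theta=\Psi(1,\alpha,\ldots,\alpha^{S-1})\prod_sb^{sd_s}.
$$

\begin{lem}
\label{lem:padic} We have
$v_p(\Theta)\ge\bigl(\sum_ss\sigma_s+o(1)\bigr)\Omega$.
\end{lem}

\begin{proof}
Take $\cO=\Z_p$ and $u_s=\alpha^s$. Since $S<p$, we have
$v_p(u_s^n-u_{s'}^n)=h$ whenever $s\ne s'$. By~\eqref{eq:rho}, in the
ring $(\Z_p[t]/(t^R))^k=\Z_p^N$ we can write
$$
\left(\frac{\rho_i+pt}{c\alpha^{j_i}}\right)_{1\le i\le k}=1+p\theta .
$$
The vector $D(u_s)^{-1}f_s$ is $(1+p\theta)^s$ multiplied by an element
of $\Z_p^\times$.

Choose a basis $e_0=1,e_1,\ldots,e_{N-1}$ of $\Z_p^N$ such that
$\theta^l$ lies in the span of $e_0,\ldots,e_l$ for each $l<S$. This
can be done inductively, because every element of a nonzero free
$\Z_p$-module of finite rank is a multiple of a primitive one. By the
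binomial theorem, the coefficient of $e_l$ in $(1+p\theta)^s$ is a
unit for $l=0$, is divisible by $p^l$ for $l\le s$, and is zero for
$l>s$.

So Lemma~\ref{lem:local} applies with $I$ the set of all indices,
$g=h$, $l(s)=0$ and $\lambda_l=(S-l)_+$. Here $\Lambda=hW$ and
$\sum_l\lambda_l^2=h^2\sum_s\sigma_s^2$. We get
\begin{align*}
\frac{v_p(\Delta)}\Omega
&\ge hW^2+SW-h\sum_s\sigma_s^2
-\frac h2\Bigl(W^2+\sum_s\sigma_s^2\Bigr)+o(1)\\
&=h\sum_{s<s'}\sigma_s\sigma_{s'}+\sum_s\sigma_s(S-h\sigma_s)+o(1).
\end{align*}
The first term is, up to $o(1)$, the contribution of the binomials
in~\eqref{eq:factor}. Since $S-h\sigma_s=s$, the lemma follows.
\end{proof}

\subsection{The size of $\Theta$}

\begin{lem}
\label{lem:size} We have
$$
\frac{\log|\Theta|}{\Omega}\le
\sum_s\sigma_s\Bigl(\log\|f_s\|+\frac s2+4\log N+5\Bigr)+o(1).
$$
\end{lem}

\begin{proof}
Let $|u_s|=1$ for all $s$. For each row omitted by $\Delta$, adjoin to
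the matrix the corresponding unit column. This gives a square matrix
with determinant $\pm\Delta$.

Choose a coordinate where $f_s$ attains its norm. Pass to the frame
$B_s'$ made of $f_s$ and the standard basis vectors for the other
coordinates. Then $|\det B_s'|=\|f_s\|$. By~\eqref{eq:rows}
and~\eqref{eq:frame}, the new determinant $\Delta'$ satisfies
\begin{equation}
\label{eq:Dprime}
\log|\Delta'|=\log|\Delta|+\Omega\sum_s\sigma_s\log\|f_s\|+o(\Omega).
\end{equation}

The $O(M)$ adjoined columns now have entries at most $\exp(O(K))$. For
the other columns we use $\binom yi\le N^ie^{y/N}$. A nonzero
coefficient $[X^\mu](B_s'X)^y$ is a product of $\mu_0$ coordinates of
$f_s$ and of binomial coefficients $\binom{y_l}{i_l}$ with
$\sum_li_l=\mu_0$. Also $r\le\mu_0$ and $x\le2K$. So the
entry~\eqref{eq:entry} has absolute value at most
$$
\|f_s\|^{\mu_0}N^{2\mu_0}e^{3K/N}.
$$
The expansion of $\Delta'$ has $\exp(O(KM\log K))$ terms. The sum of
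$3K/N$ over the rows with index $s$ is
$3(1+1/N)\sigma_s\Omega+o(\Omega)$. Hence, by~\eqref{eq:rows},
$$
\log|\Delta'|\le\Omega\sum_s\sigma_s
\bigl(2\log\|f_s\|+4\log N+4\bigr)+o(\Omega).
$$
These estimates are uniform on the torus. The factors other than
$\Psi$ in~\eqref{eq:factor} have Mahler measure $1$.
So~\eqref{eq:Dprime} gives
$$
\log\mathsf M(\Psi)=\log\mathsf M(\Delta)\le
\Omega\sum_s\sigma_s\bigl(\log\|f_s\|+4\log N+4\bigr)+o(\Omega).
$$
By Lemma~\ref{lem:mahler},
$|\Theta|\le\mathsf M(\Psi)\prod_s(a^s+b^s)^{d_s}$. Finally,
$a^s+b^s\le a^{s+1}$, so Lemma~\ref{lem:factor} and~\eqref{eq:kappa}
give $d_s\log(a^s+b^s)\le\frac12(s+1)\sigma_s\Omega+o(\Omega)$.
\end{proof}

We insert Lemmas~\ref{lem:padic} and~\ref{lem:size} in the inequality
$v_p(\Theta)\log p\le\log|\Theta|$, use~\eqref{eq:fsize}, and let
$K\to\infty$. The terms $s\log p$ cancel. After multiplying by $h$ and
using $\log2+1/2<6/5$, we are left with
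$$
12\sum_s(S-s)(s-R+1)_+\le\sum_s(S-s)\Bigl(\frac65s+4\log N+5\Bigr).
$$
The sum on the left equals $R(R+1)(R+2)/6$. On the right,
$\sum_s(S-s)s\le4R^3/3$ and $\sum_s(S-s)\le3R^2$. Thus
$$
2R^3\le\frac85R^3+3R^2(4\log N+5),
$$
and so $R\le30\log(pR)+38$. For large $p$ this contradicts
$R=\lceil40\log p\rceil$. Theorem~\ref{thm:depth} is proved.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We first show that, for most $n$, only a small proportion of the primes
$p\equiv1\pmod n$ of size about $n^2$ can lie in $\cP_n$.

\begin{lem}
\label{lem:count} Assume {\rm (Z)}, and let $A>0$. There is a set $\cE$
with $\#\cE(x)\ll x/(\log x)^A$ such that
$$
\#\cP_n(y)\ll\frac{y\log\log n}{\varphi(n)(\log n)^2}
$$
for all $n\notin\cE$ and $n^{3/2}\le y\le n^3$.
\end{lem}

\begin{proof}
We put all small $n$ in $\cE$. It then suffices to consider
$n\in(X,2X]$ and $y\in[X^{3/2},16X^3]$, where $X$ and $y$ are powers
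of two and $X$ is large. Put
$$
U=(\log X)^{A+3},\qquad z=X^{\delta/4}.
$$
Call a prime \emph{rare} if its index has a divisor in $(U,Uz]$. By
Lemma~\ref{lem:split}, the number of rare primes up to $y$ is
$$
\ll\sum_{d>U}\frac y{d\varphi(d)}+Uzy^{1-\delta/2}\log X\ll\frac yU .
$$
We put $n$ in $\cE$ if, for one of the $O(\log X)$ values of $y$, the
set $\cP_n(y)$ contains more than $y/(X(\log X)^2)$ rare primes. The
sets $\cP_n$ are disjoint, so this happens for
$$
\ll X(\log X)^3/U=X/(\log X)^A
$$
values of $n\in(X,2X]$. Summing over $X$ bounds $\#\cE(x)$. For
$n\notin\cE$, the rare primes contribute an acceptable amount.

Now let $p\in\cP_n(y)$ be a prime that is not rare. Write its index as
$dm$, where all prime factors of $d$ are at most $z$ and all those of
$m$ exceed $z$. Then $d\le U$: otherwise, multiplying the prime factors
of $d$ one at a time would give a divisor in $(U,Uz]$. Moreover,
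$m\le y/(dn)$, and $m(dnm+1)=mp$ has no prime factor up to $z$.

For fixed $d$ and $n$, this excludes $m$ from two residue classes
modulo each prime $q\le z$ with $q\nmid dn$, and from one class when
$q\mid dn$. If $dn$ is odd, no $m$ remains. Otherwise, since
$y/(dn)\ge z$, Brun's sieve~\cite[Theorem~2.2]{HR} leaves
$$
\ll\frac y{dn}\cdot\frac{dn}{\varphi(dn)(\log z)^2}
\ll\frac y{\varphi(d)\varphi(n)(\log X)^2}
$$
values of $m$. It remains to note that
$\sum_{d\le U}1/\varphi(d)\ll\log\log X$.
\end{proof}

We now prove Theorem~\ref{thm:main}. Take $\cE$ from
Lemma~\ref{lem:count}, enlarged by a finite set, and let $n\notin\cE$.
Put
$$
y=\max\{P(\Phi_n),n^{3/2}\},
$$
so that $\cP_n=\cP_n(y)$. We may assume that $y\le n^3$. The two lower
bounds in the theorem exceed $n^{3/2}$ for large $n$, so it is enough
to prove them for $y$.

By Lemma~\ref{lem:mass} and Theorem~\ref{thm:depth},
\begin{equation}
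\label{eq:final} \varphi(n)\ll\sum_{p\in\cP_n}h_p\log p
\ll(\log n)^2\,\#\cP_n(y).
\end{equation}
Lemma~\ref{lem:count} now gives $y\gg\varphi(n)^2/\log\log n$. This
proves~(i).

For~(ii), apply (ABC) to $b^n+(a^n-b^n)=a^n$. It shows that
$\log\rad(a^n-b^n)\ge(1-o(1))n\log a$ as $n\to\infty$, and therefore
$$
\sum_{p\in\cP_n}(h_p-1)\log p\le\log\frac{a^n-b^n}{\rad(a^n-b^n)}=o(n).
$$
If $\varphi(n)\ge\varepsilon n$ and $n$ is large in terms of
$\varepsilon$, Lemmas~\ref{lem:mass} and~\ref{lem:count} yield
$$
\tfrac14\varphi(n)\log a\le\sum_{p\in\cP_n}\log p
\ll\frac{y\log\log n}{\varphi(n)\log n}.
$$
The implied constant does not depend on $\varepsilon$. This
proves~(ii).

\begin{proof}[Proof of Corollary~\ref{cor:series}]
Take $A=4$. Inequality~\eqref{eq:final} does not use the assumption
$n\notin\cE$. The Brun--Titchmarsh theorem gives
$\#\cP_n(y)\ll y/(\varphi(n)\log n)$, and so
$P(\Phi_n)\gg\varphi(n)^2/\log n$ for all large $n$. Since
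$\varphi(n)\gg n/\log\log n$, for $\gamma<1$ the integers
$n\in\cE\cap(2^j,2^{j+1}]$ contribute $O(j^{-2}(\log j)^2)$ to either
series. These contributions have a finite sum.

By Theorem~\ref{thm:main}, the remaining terms of the two series are,
respectively,
$$
\ll\frac{(\log n)^\gamma(\log\log n)^3}{n}
\qquad\text{and}\qquad
\ll\frac{(\log q)^{\gamma-1}\log\log q}{q}.
$$
The first is summable over the integers for $\gamma<-1$, and the second
over the primes for $\gamma<1$.
\end{proof}

\end{document}
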